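# The hyperfinite II₁ factor is separably 𝒵-stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a gluing theorem that turns slowly varying approximate solutions of polynomial relations in the 2-norm into approximate solutions in the operator norm. We deduce that a II₁ factor is separably $\mathcal Z$-stable if and only if it is McDuff. In particular, the hyperfinite II₁ factor is separably $\mathcal Z$-stable, which answers a question from the problem list of Schafhauser, Tikuisis and White. We also show that the norm and strong closures of every unitary orbit in a finite von Neumann algebra coincide. This leads to a solution of the Ding–Hadwin uniqueness problem for nuclear C\*-algebras, without the UCT. Finally, we answer a question of Shen and Shi on the density of reducible operators.

## 1. Results and previous work

Write $\mathcal R$ for the hyperfinite II₁ factor, $\mathcal Z$ for the Jiang–Su algebra and $\mathcal Q$ for the universal UHF algebra. Systems of matrix units $(e_{ab})$ are always unital, meaning $\sum_a e_{aa}=1$.

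### Jiang–Su stability

A C\*-algebra is *separably $\mathcal D$-stable* if each separable subalgebra is contained in a separable C\*-subalgebra $A$ with $A\cong A\otimes\mathcal D$.

A II₁ factor $M$ is *McDuff* if, for every $k$, each finite subset commutes arbitrarily well in 2-norm with some system of $k\times k$ matrix units. For separable predual, this is equivalent to $M\cong M\bar\otimes\mathcal R$ [McD].

It was known that the tracial ultrapower $\mathcal R^\omega$ is separably $\mathcal Z$-stable and that factors without property Γ are not. The question for $\mathcal R$ appears in [STW, Problem XCIV]. Hua and White [HW] record it as open in 2026.

**Theorem A.** For a II₁ factor $M$, the following are equivalent.

1. $M$ is McDuff.
2. For every $k$, each finite subset of $M$ commutes arbitrarily well **in operator norm** with some system of $k\times k$ matrix units.
3. $M$ is separably $\mathcal Q$-stable.
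4. $M$ is separably $\mathcal Z$-stable.

In particular, $\mathcal R$ is separably $\mathcal Z$-stable.

The new implication is (1)⇒(2). It cannot come from approximating $\mathcal R$ in norm by finite-dimensional subalgebras. Indeed, Ozawa [Oz] showed that $\mathcal R$ is not even quasidiagonal.

### Uniqueness of embeddings

Unital \*-homomorphisms $\varphi,\psi:A\to M$ are *approximately unitarily equivalent* if, for every finite $F\subset A$ and $\varepsilon>0$, some unitary $u\in M$ satisfies $\|u\varphi(a)u^*-\psi(a)\|<\varepsilon$ for $a\in F$. They have the *same $M$-rank* if the supports of $\varphi(a)$ and $\psi(a)$ are equivalent for every $a\ge0$. Ding and Hadwin [DH] asked when the second condition implies the first. The best previous results are these.

- It does for type I factors, by Voiculescu [V1] and Hadwin [Ha].
- It does for separable nuclear $A$ and type III factors with separable predual, by work of Kirchberg and Gabe; see [HW, Appendix A].
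- For II₁ factors, Hua and White [HW] proved it for faithful nuclear maps from separable exact algebras satisfying the universal coefficient theorem (UCT). This extended [DH, LHL].
- For II$_\infty$ factors, it was known for full maps from nuclear algebras, and for approximately subhomogeneous domains [LSS, LHL].

Sherman [Sh1] described the norm and strong\* closures of unitary orbits of normal operators. Our next theorem assumes neither normality nor amenability.

**Theorem B.** Let $M$ be a finite von Neumann algebra.

1. For every $x\in M^n$, the orbit $\{uxu^*:u\in M\text{ unitary}\}$ has the same closure in the norm and strong topologies.
2. Let $A$ be a unital C\*-algebra. Let $\varphi,\psi:A\to M$ be unital \*-homomorphisms that agree on the center-valued trace. If $\varphi(A)''$ is injective, then $\varphi$ and $\psi$ are approximately unitarily equivalent.

Part (2) applies whenever $A$ is nuclear, and to arbitrary $A$ when $M=\mathcal R$. For example, every automorphism of $\mathcal R$ is a point-norm limit of a net of inner automorphisms.

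**Theorem C.** Let $A$ be a separable unital nuclear C\*-algebra, and let $M$ be any von Neumann algebra with separable predual. Unital \*-homomorphisms $\varphi,\psi:A\to M$ with the same $M$-rank are approximately unitarily equivalent.

If $M$ is a II$_\infty$ factor, one can also arrange that $u\varphi(a)u^*-\psi(a)$ lies in the closed ideal generated by the finite projections, for every $a\in A$.

### Reducible operators

An element of a factor is *reducible* if it commutes with a nontrivial projection of the factor. It is *$k$-divisible* if it commutes with a system of $k\times k$ matrix units.

Halmos's eighth problem asked whether the reducible operators are norm dense in $B(\ell^2)$. They are [V1], and the same holds in properly infinite factors with separable predual [HMS]. Shen and Shi [SS] proved that they are nowhere dense in II₁ factors without property Γ. They asked whether density holds in property Γ factors with separable predual.

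For $\mathcal R$, Fang, Jiang, Ma and Shi [FJMS] approximated the elements of the subalgebra $C^*(u,W^*(v))$, where $u,v$ are irrational rotation generators. Sherman [Sh2] left open the norm density of $k$-divisible operators in II₁ factors.

**Theorem D.**

1. Let $2\le k<\infty$. In a II₁ factor with separable predual, the $k$-divisible operators are norm dense if and only if the factor is McDuff. In particular, the reducible operators are norm dense in $\mathcal R$.
2. There is a II₁ factor with separable predual and property Γ in which the reducible operators are not norm dense.

### The method

Our method resembles Shi's construction of irreducible perturbations [Shi], which cuts the identity into a sequence of finite projections adapted to the operator, makes a construction in each corner, and links consecutive corners by a small tridiagonal perturbation.

We use a block decomposition to create approximate commutation rather than destroy it. The $j$-th block carries the $j$-th member of a sequence of approximate solutions. We choose the partition so that this block avoids the projection on which that solution has a large error. Only the interaction between nearby blocks then remains to be estimated.

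Slow variation along a tridiagonal decomposition goes back to Berg [Be] and Voiculescu [V2]. Lemma 2.3 uses the joint distribution trick of Connes [Co].

## 2. The gluing theorem

In this section, $M$ has a faithful normal semifinite trace $\tau$, and $\|a\|_2=\tau(a^*a)^{1/2}$. An element has *finite rank* if its range projection has finite trace. The norm closure of the finite-rank elements is an ideal $\mathcal K$ containing $M\cap L^2(M,\tau)$.

Operations on tuples are entrywise, with $\|x\|=\max_l\|x_l\|$ and $\|x\|_2^2=\sum_l\|x_l\|_2^2$.

**Theorem 2.1.** Let $\mathcal P$ be a finite set of noncommutative \*-polynomials in $n$ variables. There is a constant $C$, depending only on $\mathcal P$, with the following property.

Let $\eta>0$, and let $z_0,z_1,\dots$ be $n$-tuples of contractions in $M$. Suppose that

- $\|z_{j+1}-z_j\|\le\eta$ for all $j$;
- for each $p\in\mathcal P$, we have $p(z_j)=b_{p,j}+c_{p,j}$ in $M$, where $\|c_{p,j}\|\le\eta$ and $\sup_j2^{j^2}\|b_{p,j}\|_2<\infty$.

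Then there is $z\in M^n$ with $\|z\|\le3$ and
$$\|p(z)\|\le C\eta\qquad(p\in\mathcal P).$$
The entries of $z-z_0$ have finite rank. Any coordinate of $z_j$ that is independent of $j$ has the same value in $z$.

*Proof.* Let $d\ge1$ bound the degrees of the polynomials.

**Step 1: the partition.** Put
$$q_j=\bigvee_{p\in\mathcal P}1_{(\eta,\infty)}(|b_{p,j}|).$$
By the spectral theorem and Chebyshev's inequality,
$$\|p(z_j)(1-q_j)\|\le2\eta,\qquad \tau(q_j)=O(4^{-j^2}).\tag{2.1}$$

For $i\ge0$, let $S_i$ consist of $1$ and all entries of $z_j$ and $z_j^*$ with $|j-i|\le d+1$. This set has at most $\Lambda=1+2n(2d+3)$ elements.

Set $f_i=1$ for $i\le0$. For $i\ge1$, let $f_i$ be the supremum of the range projections of all the elements
$$s_is_{i+1}\cdots s_jq_j\qquad(j\ge i-1,\ s_m\in S_m).$$
For $j=i-1$, this expression means $q_{i-1}$.

For a given $j$, there are at most $\Lambda^j$ such elements. Each has a range projection of trace at most $\tau(q_j)$. Hence
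$$\tau(f_i)\le\sum_{j\ge i-1}\Lambda^j\tau(q_j)\qquad(i\ge1).$$
By (2.1), this is finite and tends to zero. The definition also gives
$$q_i\le f_{i+1},\qquad sf_{i+1}=f_isf_{i+1}\quad(i\ge0,\ s\in S_i).\tag{2.2}$$
Taking $s=1$ shows that the $f_i$ decrease. The projections $e_j=f_j-f_{j+1}$ are therefore orthogonal, vanish for $j<0$, and sum to $1$. Since $e_j\le1-q_j$,
$$\|p(z_j)e_j\|\le2\eta\qquad(p\in\mathcal P).\tag{2.3}$$

**Step 2: band structure.** Let $s$ be an entry of $z_j$ or $z_j^*$, and let $i\ge0$ satisfy $|i-j|\le d$.

By (2.2), $se_i=f_{i-1}se_i$; this is trivial when $i=0$. Applying (2.2) to $s^*\in S_{i+1}$ and taking adjoints gives $f_{i+2}s=f_{i+2}sf_{i+1}$. Thus $f_{i+2}se_i=0$, and so
$$se_i=(e_{i-1}+e_i+e_{i+1})se_i.\tag{2.4}$$

We will use the following estimate. Suppose a bounded sequence satisfies $a_j=a_je_j$, and $e_ia_j=0$ for $|i-j|>r$. Then $\sum_ja_j$ converges strongly, and
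$$\Big\|\sum_ja_j\Big\|\le(2r+1)\sup_j\|a_j\|.\tag{2.5}$$
Indeed, within each residue class modulo $2r+1$, the terms have orthogonal left supports and orthogonal right supports.

**Step 3: gluing.** For a \*-polynomial $p$ of degree at most $d$, define
$$G(p)=\sum_{j\ge0}p(z_j)e_j.$$
If $w$ is a word of length $r\le d$, then (2.4) gives $e_iw(z_j)e_j=0$ for $|i-j|>r$. Hence $G$ is well defined and linear, with $G(1)=1$ and $\|G(w)\|\le2r+1$.

Let $X_1,\dots,X_n$ be the variables, and put
$$z=(G(X_1),\dots,G(X_n)).$$
Then $\|z\|\le3$, and constant coordinates are preserved. Also $(z-z_0)e_0=0$, while $1-e_0=f_1$ has finite trace. So the entries of $z-z_0$ have finite rank.

Both $G(X_l^*)$ and $G(X_l)^*$ are tridiagonal with respect to $(e_j)$. Their $(i,j)$ entries are $e_iX_l(z_j)^*e_j$ and $e_iX_l(z_i)^*e_j$, respectively. Therefore
$$\|G(X_l^*)-G(X_l)^*\|\le2\eta.\tag{2.6}$$

For a letter $Y\in\{X_l,X_l^*\}$ and a word $w$ of length $r<d$, we have
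$$G(Y)G(w)-G(Yw)=\sum_{j\ge0}\ \sum_{\substack{i\ge0\\|i-j|\le r}}\big(Y(z_i)-Y(z_j)\big)e_iw(z_j)e_j.$$
The $j$-th term has norm at most $r(2r+1)\eta$. By (2.4), it is annihilated on the left by $e_m$ whenever $|m-j|>r+1$. Thus (2.5) gives
$$\|G(Y)G(w)-G(Yw)\|\le d(2d+1)^2\eta.\tag{2.7}$$

By (2.6), (2.7) and induction on word length, $\|p(z)-G(p)\|\le C'\eta$ for $p\in\mathcal P$, where $C'$ depends only on $\mathcal P$. Finally, (2.3) and (2.5) give $\|G(p)\|\le2(2d+1)\eta$. ∎

**Corollary 2.2.** For every $r\ge1$ and $\varepsilon>0$, there is $\eta>0$ with the following property. Let $x,y$ be $r$-tuples of contractions. Let $u_0,u_1,\dots$ be unitaries such that
$$\|u_{j+1}-u_j\|\le\eta,\qquad u_jx-yu_j=b_j+c_j,$$
where $\|c_j\|\le\eta$ and $\sup_j2^{j^2}\|b_j\|_2<\infty$. Then there is a unitary $u$ with $\|ux-yu\|<\varepsilon$ and $u-u_0\in\mathcal K$.

*Proof.* Apply Theorem 2.1 to $z_j=(x,y,u_j)$, using the unitary and intertwining relations. We obtain $w$ with $w-u_0\in\mathcal K$ and
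$$\|w^*w-1\|,\ \|ww^*-1\|,\ \|wx-yw\|\le C\eta.$$
Choose $\eta$ so that $3C\eta<\min(1,\varepsilon)$. Then $w$ is invertible, and $u=w|w|^{-1}$ satisfies $\|u-w\|\le C\eta$. Hence $\|ux-yu\|\le3C\eta$. Since $|w|-1\in\mathcal K$, we also have $u-u_0\in\mathcal K$. ∎

The next lemma supplies the slowly varying sequences. The essential point is that its Lipschitz constant does not depend on $\delta$.

**Lemma 2.3.** Let $a,b$ be finite tuples in $M\cap L^2(M,\tau)$. Suppose unitaries $v,v'$ satisfy
$$\|va-bv\|_2\le\delta,\qquad\|v'a-bv'\|_2\le\delta.$$
Then there is a path of unitaries $U(t)\in W^*(v,v')$, $0\le t\le1$, from $v$ to $v'$, which is $2\pi$-Lipschitz in operator norm and satisfies
$$\|U(t)a-bU(t)\|_2\le\delta+\pi(2\delta\|a\|_2)^{1/2}.$$

*Proof.* Put $w=v^*v'$. Then $\|[w,a]\|_2=\|v'av'^*-vav^*\|_2\le2\delta$.

Left and right multiplication by $w$ are commuting unitaries on $L^2(M,\tau)$. Let $\nu$ be the sum of their joint spectral measures at the vectors $a_l$. This measure on $\mathbb T^2$ has mass $\|a\|_2^2$. For bounded Borel $f$,
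$$\|[f(w),a]\|_2^2=\int|f(\zeta)-f(\xi)|^2\,d\nu(\zeta,\xi).$$

For $s\in[0,2\pi]$, let $\arg_s$ be the argument with values in $[s-2\pi,s)$. Suppose $\zeta,\xi$ have arc distance $\rho\le\pi$. Then $|\arg_s\zeta-\arg_s\xi|$ equals $2\pi-\rho$ on a set of $s$ of measure $\rho$, and equals $\rho$ otherwise. Therefore
$$\frac1{2\pi}\int_0^{2\pi}|\arg_s\zeta-\arg_s\xi|^2\,ds=\rho(2\pi-\rho)\le\pi^2|\zeta-\xi|.$$
By Fubini and Cauchy–Schwarz, there is $s$ such that $h=\arg_s(w)$ satisfies
$$\|[h,a]\|_2^2\le\pi^2\|a\|_2\|[w,a]\|_2\le2\pi^2\delta\|a\|_2.$$

Set $U(t)=ve^{ith}$. We have $\|h\|\le2\pi$ and $\|[e^{ith},a]\|_2\le\|[h,a]\|_2$. The estimate follows from
$$U(t)a-bU(t)=v[e^{ith},a]+(va-bv)e^{ith}.\qquad∎$$

## 3. Proof of Theorem A

Fix a finite tuple $x$ of self-adjoint contractions in the II₁ factor $M$, and fix $k$. For a system $e$ of $k\times k$ matrix units, write $[e,x]$ for the tuple of all commutators $[e_{ab},x_l]$.

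**Lemma 3.1.** For every $\gamma>0$, there is $\delta>0$ with the following property. If two systems $e,e'$ satisfy $\|[e,x]\|_2,\|[e',x]\|_2\le\delta$, then $vev^*=e'$ for some unitary $v$ with $\|[v,x]\|_2\le\gamma$.

*Proof.* Otherwise there are counterexamples $e^{(n)},e'^{(n)}$ for a fixed $\gamma$ and $\delta=1/n$. They define systems $e,e'$ in the finite von Neumann algebra $N=W^*(x)'\cap M^\omega$, where $M^\omega$ is a tracial ultrapower.

Both $e_{11}$ and $e'_{11}$ have center-valued trace $1/k$ in $N$. So there is $w\in N$ with $w^*w=e_{11}$ and $ww^*=e'_{11}$.

Represent $w$ by contractions $t_n\in e_{11}'^{(n)}Me_{11}^{(n)}$. Since $M$ is a finite factor, we can extend the partial isometry in the polar decomposition to get
$$t_n=w_n|t_n|,\qquad w_n^*w_n=e_{11}^{(n)},\qquad w_nw_n^*=e_{11}'^{(n)}.$$
The sequence $(|t_n|)$ represents $e_{11}$, so $(w_n)$ also represents $w$. The unitaries
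$$v_n=\sum_a e_{a1}'^{(n)}w_ne_{1a}^{(n)}$$
conjugate $e^{(n)}$ to $e'^{(n)}$ and represent an element of $N$. Thus $\lim_\omega\|[v_n,x]\|_2=0$, a contradiction. ∎

**(1)⇒(2).** Fix an integer $L\ge1$, and put $\gamma_m=2^{-L^2(m+1)^2}$. Choose $\beta_m>0$ such that
$$\beta_m+\pi(2\beta_m\|x\|_2)^{1/2}\le\gamma_m.$$
Choose a decreasing sequence $0<\delta_m\le\gamma_m$ such that $\delta_m$ works for $\beta_m$ in Lemma 3.1.

Since $M$ is McDuff, there are systems $e^{(m)}$ with $\|[e^{(m)},x]\|_2\le\delta_m$. Lemma 3.1 gives unitaries $v_m$ with
$$v_me^{(m)}v_m^*=e^{(m+1)},\qquad\|[v_m,x]\|_2\le\beta_m.$$
By Lemma 2.3, there are $2\pi$-Lipschitz unitary paths $V_m$ from $1$ to $v_m$ with $\|[V_m(t),x]\|_2\le\gamma_m$. Define
$$e(m+t)=V_m(t)e^{(m)}V_m(t)^*\qquad(m\ge0,\ 0\le t\le1).$$
This is a $4\pi$-Lipschitz path of systems of matrix units. On $[m,m+1]$, it satisfies $\|[e_{ab}(t),x]\|_2\le3\gamma_m$. In particular,
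$$\|[e_{ab}(j/L),x]\|_2\le3\cdot2^{-j^2}.$$

Apply Theorem 2.1 to $z_j=(x,e(j/L))$ with $\eta=4\pi/L$, using the polynomials
$$E_{ab}E_{cd}-\delta_{bc}E_{ad},\qquad E_{ab}^*-E_{ba},\qquad\sum_aE_{aa}-1,\qquad[E_{ab},X_l].$$
We obtain elements $\tilde e_{ab}$ of norm at most $3$ that satisfy the matrix unit relations and commute with $x$, all up to $4\pi C/L$ in norm. The constant $C$ is independent of $L$.

The matrix unit relations are stable: sufficiently accurate approximate systems in a C\*-algebra are arbitrarily close in norm to exact systems [Gl]. Taking $L$ large proves (2).

**(2)⇒(3).** Start with a separable unital subalgebra. Adjoin matrix units of all sizes that commute, to every tolerance $1/n$, with each finite subset of a countable dense set. Repeat this countably many times and take the closure. The resulting separable algebra $A$ itself satisfies (2).

Let $(a_i)$ be dense in $A$. Choose unital \*-homomorphisms $\alpha_n:M_{n!}(\mathbb C)\to A$ with
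$$\|[\alpha_n(y),a_i]\|\le\|y\|/n\qquad(i\le n).$$
They induce a unital \*-homomorphism
$$\mathcal Q=\overline{\bigcup_nM_{n!}(\mathbb C)}\longrightarrow\big(\ell^\infty(A)/c_0(A)\big)\cap A'.$$
For separable unital $A$, the existence of such a map implies $A\cong A\otimes\mathcal Q$ [TW, §2].

**(3)⇒(4).** This follows from $\mathcal Q\cong\mathcal Q\otimes\mathcal Z$ [JS].

**(4)⇒(1).** Recall that $\mathcal Z\cong\mathcal Z^{\otimes\infty}$ [JS]. Thus any finite set $F$, together with $1$, lies in a subalgebra of the form $A\otimes\mathcal Z^{\otimes\infty}$.

Approximate $F$ by elements involving only finitely many copies of $\mathcal Z$. These elements commute with the weak closure of a later copy. That closure is a II₁ factor, since $\mathcal Z$ is simple, infinite dimensional and has a unique trace. It therefore contains matrix units of every size. ∎

## 4. Proof of Theorem B

A finite von Neumann algebra is a direct product of algebras with faithful normal tracial states. The hypotheses pass to each summand, and unitaries chosen in the summands with a common tolerance can be assembled. So assume that $M$ has a faithful normal tracial state $\tau$.

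**(1).** Let $y$ lie in the strong closure of the orbit of $x$, and hence in its 2-norm closure. We may assume $\|x\|,\|y\|\le1$. Given $\varepsilon>0$, take $\eta$ from Corollary 2.2 and an integer $L\ge2\pi/\eta$.

Choose a decreasing sequence $\delta_m>0$ with
$$\delta_m+\pi(2\delta_m\|x\|_2)^{1/2}\le2^{-L^2(m+1)^2}.$$
Choose unitaries $v_m$ with $\|v_mx-yv_m\|_2\le\delta_m$. Lemma 2.3 joins $v_m$ to $v_{m+1}$ over the interval $[m,m+1]$, giving a $2\pi$-Lipschitz path $U$ on $[0,\infty)$.

The unitaries $u_j=U(j/L)$ satisfy
$$\|u_{j+1}-u_j\|\le\eta,\qquad\|u_jx-yu_j\|_2\le2^{-j^2}.$$
Corollary 2.2 gives a unitary $u$ with $\|uxu^*-y\|<\varepsilon$.

**(2).** We recall the standard argument for equivalence in 2-norm. Let $T$ be the center-valued trace. Since $\tau\varphi=\tau\psi$, the assignment $\varphi(a)\mapsto\psi(a)$ extends to a normal \*-homomorphism $\theta:\varphi(A)''\to M$. By normality, $T\theta=T$.

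Let $x$ be a finite tuple in $\varphi(A)$. The algebra $W^*(x)$ has separable predual. It is injective, being the range of a conditional expectation on $\varphi(A)''$. By Connes's theorem [Co], it is hyperfinite.

Given $\delta>0$, choose a unital finite-dimensional subalgebra $D\subset W^*(x)$ and a tuple $x'$ in $D$ with $\|x-x'\|_2<\delta$. Every projection $e\in D$ is equivalent to $\theta(e)$, because $T\theta=T$. Hence $\theta|_D=\operatorname{Ad}v$ for a unitary $v\in M$, and
$$\|vxv^*-\theta(x)\|_2<2\delta.$$
Part (1) now applies. ∎

## 5. Proof of Theorem C

We first extend Theorem B(2) to semifinite subalgebras.

**Proposition 5.1.** Let $(M,\tau)$ be a II$_\infty$ factor with separable predual. Let $N\subset M$ be an injective von Neumann subalgebra, with unit $P$, on which $\tau$ is semifinite. Let $\theta:N\to M$ be a normal trace-preserving \*-homomorphism.

Given self-adjoint contractions $x_1,x_2,\ldots\in N$, an integer $r\ge1$ and $\varepsilon>0$, there is $u\in M$ with $u^*u=P$ and $uu^*=\theta(P)$ such that
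$$ux_lu^*-\theta(x_l)\in\mathcal K\quad(l\ge1),\qquad\|ux_lu^*-\theta(x_l)\|<\varepsilon\quad(l\le r).$$

*Proof.* **Step 1: tridiagonal form.** By taking finite suprema of range projections, choose finite-trace projections $p_n\uparrow P$ in $N$, $n\ge0$, with
$$x_lp_n=p_{n+1}x_lp_n\qquad(l\le r+n).$$
Put $g_0=p_0$ and $g_n=p_n-p_{n-1}$. Then $x_1,\dots,x_r$ are tridiagonal with respect to $(g_n)$.

Every other $x_l$ differs from its tridiagonal part by an element of $p_lNp_l$. This element and its image under $\theta$ have finite rank. We may therefore replace each such $x_l$ by its tridiagonal part; for $l>r$ we will use only that $x_l$ is bounded.

Each $g_n$ is equivalent to $\theta(g_n)$. After conjugating $\theta$ by a partial isometry, we may assume $\theta(g_n)=g_n$ for all $n$. We now work in $PMP$ and write $1$ for $P$. The elements $y_l=\theta(x_l)$ are also tridiagonal.

**Step 2: intertwining on finite corners.** Fix $n$. We claim that there are unitaries $v$, commuting with every $g_i$, for which the numbers
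$$\|(vx_l-y_lv)p_n\|_2\qquad(l\le r+n)$$
are arbitrarily small.

Apply Theorem B(2) to the inclusion and to $\theta$, viewed as maps $p_{n+1}Np_{n+1}\to p_{n+1}Mp_{n+1}$. We get a unitary $v'$ of this corner that almost intertwines $x_lp_n$ with $y_lp_n$ and almost commutes with $g_0,\dots,g_{n+1}$, in norm. The element $\sum_{i\le n+1}g_iv'g_i$ is close to $v'$. Take its unitary polar part in the corner and add $1-p_{n+1}$. This proves the claim.

**Step 3: a path.** Take $\eta$ from Corollary 2.2 and an integer $L\ge4\pi/\eta$. Put
$$n_m=L^2(m+1)^2,\qquad a_m=(x_lp_{n_m})_{l\le r+n_m}.$$
Choose decreasing $\delta_m>0$ with $\delta_m+\pi(2\delta_m\|a_m\|_2)^{1/2}\le4^{-n_m}$.

Step 2 gives unitaries $v_m$, commuting with every $g_i$, such that $\|v_ma_m-\theta(a_m)v_m\|_2\le\delta_m$. Multiplying the inequality for $m+1$ on the right by $p_{n_m}$ shows that $v_{m+1}$ also satisfies this bound for $a_m$.

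Lemma 2.3 therefore gives a $2\pi$-Lipschitz unitary path $U$ on $[0,\infty)$, commuting with every $g_i$, such that
$$\|U(t)a_m-\theta(a_m)U(t)\|_2\le4^{-n_m}\qquad(m\le t\le m+1).$$
Set $U_{j,n}=U\big((j+\sqrt n)/L\big)$. If $(j+\sqrt n)/L\le m+1$, then both $n$ and $j^2$ are at most $n_m$. Hence
$$\|(U_{j,n}x_l-y_lU_{j,n})g_n\|_2\le2^{-n-j^2}\qquad(l\le r+n).\tag{5.1}$$

**Step 4: gluing.** The unitaries $u_j=\sum_nU_{j,n}g_n$ satisfy $\|u_{j+1}-u_j\|\le\eta$. Moreover,
$$u_jx_l-y_lu_j=\sum_n(U_{j,n}x_l-y_lU_{j,n})g_n+\sum_{|i-n|=1}g_i(U_{j,i}-U_{j,n})x_lg_n.$$

The second sum has norm at most $4\pi\|x_l\|/L$. It lies in $\mathcal K$, because its entries have finite rank and their norms tend to zero.

The first sum is therefore bounded. By (5.1), it lies in $L^2$ for every $l$, since the finitely many terms with $r+n<l$ have finite rank. For $l\le r$, its 2-norm is at most $2\cdot2^{-j^2}$.

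Thus $u_0x_l-y_lu_0\in\mathcal K$ for every $l$. Corollary 2.2, applied to the first $r$ coordinates, gives a unitary $u\in u_0+\mathcal K$ with the required properties. ∎

We now prove Theorem C. For a factor with trace $\tau$, equality of ranks implies $\tau\varphi=\tau\psi$ on $A_+$, because
$$\tau(\varphi(a))=\int_0^\infty\tau\big(\operatorname{supp}\varphi((a-t)_+)\big)\,dt.\tag{5.2}$$
So Theorem B(2) covers finite factors.

Two further cases are known. Unital representations on a Hilbert space with the same rank are approximately unitarily equivalent [Ha]. So are unital maps with the same kernel from a separable nuclear algebra into a type III factor with separable predual [HW, Appendix A].

**II$_\infty$ factors.** For possibly nonunital \*-homomorphisms $\alpha,\beta$ from $A$ into matrix algebras over $M$, write $\alpha\sim\beta$ if the following holds. For every finite $F\subset A$ and $\varepsilon>0$, there is a partial isometry $u$ from $\alpha(1)$ to $\beta(1)$ such that $u\alpha(a)u^*-\beta(a)$ has entries in $\mathcal K$ for all $a$, and has norm less than $\varepsilon$ for $a\in F$. This is an equivalence relation compatible with direct sums.

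We use the absorption theorem of Li, Shen and Shi [LSS, Theorem 5.2.2], applied to the separable nuclear algebra $\varphi(A)$:

> If a \*-homomorphism $\rho:A\to M$ vanishes on $\varphi^{-1}(\mathcal K)$, then $\varphi\sim\varphi\oplus\rho$.

Let $I_0$ be the \*-ideal of elements $a$ such that $\varphi(a)$ has finite rank. The rank hypothesis shows that $\psi$ defines the same ideal. For $a\ge0$, we have $\varphi(a)\in\mathcal K$ exactly when $(a-t)_+\in I_0$ for all $t>0$. Thus
$$I:=\overline{I_0}=\varphi^{-1}(\mathcal K)=\psi^{-1}(\mathcal K).$$

Let $N$ and $\tilde N$ be the weak closures of $\varphi(I)$ and $\psi(I)$, with units $P$ and $Q$. They are central summands of $\varphi(A)''$ and $\psi(A)''$, so they are injective. The trace is semifinite on both, since they are generated by finite-rank elements.

Take an approximate unit $(a_i)$ for $I$ consisting of positive contractions in $I_0$. For $z\in N\cap L^2$, we have $z\varphi(a_i)\to z$ in $L^2$. Each $z\varphi(a_i)$ lies in the $L^2$-closure of $\varphi(Ia_i)$, by Kaplansky's density theorem. Hence $\varphi(I_0)$ is dense in $L^2(N)$, and similarly for $\psi$.

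By (5.2), the map $\varphi(a)\mapsto\psi(a)$, $a\in I_0$, extends to a unitary $L^2(N)\to L^2(\tilde N)$ intertwining the left actions of $A$. It implements a normal isomorphism $\theta:N\to\tilde N$ with
$$\theta(\varphi(a)P)=\psi(a)Q\qquad(a\in A).$$
This isomorphism preserves the trace, since for $z\in N_+$,
$$\tau(\theta(z))=\lim_i\langle\theta(z)\psi(a_i),\psi(a_i)\rangle=\lim_i\langle z\varphi(a_i),\varphi(a_i)\rangle=\tau(z).$$

Write $\varphi_0=P\varphi$, $\varphi_1=(1-P)\varphi$, $\psi_0=Q\psi$ and $\psi_1=(1-Q)\psi$. Proposition 5.1 gives $\varphi_0\sim\psi_0$. Both $\varphi_1$ and $\psi_1$ vanish on $I$. Applying absorption twice gives
$$\varphi\ \sim\ \varphi_0\oplus\varphi_1\oplus\psi_1\ \sim\ \psi_0\oplus\varphi_1\oplus\psi_1\ \sim\ \psi.$$
This proves the II$_\infty$ case, including the assertion about $\mathcal K$.

**General $M$.** Take the central decomposition $M=\int^\oplus M_s\,d\mu(s)$, and disintegrate the maps as $\varphi_s,\psi_s$. Let $D\subset A_+$ be countable and dense. Outside one null set, $\varphi_s$ and $\psi_s$ have the same rank on all $(a'-t)_+$ with $a'\in D$ and rational $t>0$.

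Write $d_s(b)$ for the Murray–von Neumann dimension of the support of $b$ in $M_s$. Given $a\in A_+$ and rational $t>0$, choose $a'\in D$ with $\|a-a'\|<t$. Comparison of spectral projections gives
$$d_s\big(\varphi_s((a-2t)_+)\big)\le d_s\big(\varphi_s((a'-t)_+)\big)=d_s\big(\psi_s((a'-t)_+)\big)\le d_s(\psi_s(a)).$$
Letting $t\downarrow0$ and using symmetry shows that $\varphi_s$ and $\psi_s$ have the same $M_s$-rank.

Fix a finite set $F$ and $\varepsilon>0$. By the factor cases, for almost every $s$ there is a unitary $u\in M_s$ with
$$\|u\varphi_s(a)u^*-\psi_s(a)\|\le\varepsilon\qquad(a\in F).$$
After discarding a null set, these conditions define a Borel set of pairs $(s,u)$, with the strong\* topology on the unit ball. Here membership in $M_s$ is expressed by commutation with countably many Borel fields generating $M_s'$. Von Neumann's measurable selection theorem gives a measurable choice $u_s$. The unitary $\int^\oplus u_s\,d\mu(s)$ satisfies the same bound. ∎

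## 6. Proof of Theorem D

**(1).** Suppose $M$ is McDuff, and let $x\in M$. For any system $e$ of $k\times k$ matrix units, the element $x'=\sum_ae_{a1}xe_{1a}$ commutes with $e$, and
$$\|x-x'\|\le\sum_a\|[x,e_{a1}]\|.$$
Theorem A makes this arbitrarily small.

The converse follows from known results. Density of the $k$-divisible operators implies density of the reducible ones, so $M$ has property Γ [SS]. It is therefore singly generated [GP]. A singly generated II₁ factor with strongly dense $k$-divisible operators is McDuff [Sh2, §2].

**(2).** Let the free group $\mathbb F_3=\langle a,b,c\rangle$ act on $B=L^\infty(\mathbb T)$, with $a,b$ acting trivially and $c$ acting by an irrational rotation. Put $N=B\rtimes\mathbb F_3$. Let $u_g$ be the canonical unitaries and $E:N\to B$ the trace-preserving conditional expectation.

The conjugation action of $\langle a,b\rangle$ on $\mathbb F_3\setminus\{1\}$ has cyclic stabilizers. Its conjugation representation on
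$$L^2(N)\ominus L^2(B)=L^2(B)\otimes\ell^2(\mathbb F_3\setminus\{1\})$$
is therefore weakly contained in the regular representation. Since $\langle a,b\rangle$ is nonamenable, there is $\kappa>0$ with
$$\|y-E(y)\|_2\le\kappa\max_{g=a,b}\|[u_g,y]\|_2\qquad(y\in N).\tag{6.1}$$

By (6.1) and ergodicity of the rotation, $N$ is a II₁ factor. It has property Γ, because suitable nonzero powers of the coordinate function on $\mathbb T$ form a central sequence of trace-zero unitaries.

Choose $\varepsilon>0$ so that $\lambda=\kappa^2\varepsilon^2$ satisfies $\varepsilon+4\lambda<1$.

*Claim.* If a projection $p\in N$ satisfies $\|[p,u_g]\|\le\varepsilon$ for $g=a,b,c$, then $p\in\{0,1\}$.

Put $h=E(p)$. Every projection $e\in B$ commutes with $u_a$ and $u_b$. Applying (6.1) to $pe$ gives
$$\tau(e(h-h^2))=\|(p-h)e\|_2^2\le\lambda\tau(e).$$
Hence $0\le h-h^2\le\lambda$, so $q=1_{[1/2,1]}(h)$ satisfies $\|h-q\|\le2\lambda$.

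The expectation is equivariant, so $\|u_chu_c^*-h\|\le\varepsilon$. It follows that
$$\|u_cqu_c^*-q\|\le\varepsilon+4\lambda<1.$$
These two projections commute, so they are equal. By ergodicity, $q\in\{0,1\}$. Replacing $p$ by $1-p$ if necessary, we may assume $\|h\|\le2\lambda$.

As in [SS], the norm bound on the commutators gives a relative 2-norm bound:
$$\|[u_g,p]\|_2^2=\|(1-p)u_gp\|_2^2+\|pu_g(1-p)\|_2^2\le2\varepsilon^2\tau(p).$$
Using (6.1) again,
$$\tau(p)=\tau(h^2)+\|p-h\|_2^2\le4\lambda\tau(p).$$
Thus $p=0$, which proves the claim.

Now let $M=M_4(\mathbb C)\otimes N$, which also has property Γ. Put
$$T=\operatorname{diag}(1,2,3,4)+i\begin{pmatrix}0&1&1&1\\1&0&u_a&u_b\\1&u_a^*&0&u_c\\1&u_b^*&u_c^*&0\end{pmatrix}.$$
The real part of $T$ generates the diagonal matrix units. The first row of the imaginary part then gives all the matrix units. Hence $C^*(T)$ contains $M_4(\mathbb C)\otimes1$ and $1\otimes u_g$ for $g=a,b,c$.

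Suppose $T$ is a norm limit of reducible operators. Then there are nontrivial projections $P_m\in M$ that asymptotically commute in norm with every element of $C^*(T)$. Averaging over the unitary group of $M_4(\mathbb C)$ and applying functional calculus gives projections $p_m\in N$ with $\|P_m-1\otimes p_m\|\to0$.

For large $m$, the projection $p_m$ is nontrivial and satisfies the hypothesis of the claim. This is a contradiction. ∎

We do not know whether norm density of the reducible operators forces a II₁ factor with separable predual to be McDuff.
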